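\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bd}{\boldsymbol\partial}
\newcommand{\tU}{\widetilde U}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Div}{\mathbf{div}}

\title[The critical exponent of companion laws]{The critical H\"older exponent of companion laws for systems of conservation laws with a convective field}
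\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak solutions of any system of conservation laws satisfy its companion laws if they are H\"older continuous with exponent above $1/3$. In the H\"older scale, optimality of this exponent has been established only for particular equations.

We determine the critical exponent for general systems, hyperbolic or not, that have a linearly degenerate convective field and satisfy two rank conditions on the flux. There are exactly two possibilities, and an algebraic test decides between them. Either the companion law holds for every continuous weak solution, or for every $\alpha<1/3$ it fails for some solution of class $C^\alpha$. In the second case the total amount of the companion quantity can be prescribed as a function of time.

The hypotheses can be checked by linear algebra. We do so for incompressible, compressible and relativistic fluids and for flows in porous media.

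\medskip
\noindent{\bf Keywords}: Onsager's conjecture, companion law, entropy, convex integration
\end{abstract}

\maketitle

\section{Introduction}

Onsager \cite{Ons} predicted that solutions of the incompressible Euler system conserve energy when their H\"older exponent exceeds $1/3$, and may fail to do so below this value. The first half of the prediction was proved in \cite{CET}, following \cite{Ey}. It turned out not to depend on the form of the equation: Gwiazda, Mich\'alek and \'Swierczewska-Gwiazda \cite{GMS} extended it to all systems of conservation laws, see also \cite{BGSTW}. The second half has been proved one system at a time. The purpose of this paper is to prove it under structural assumptions on a general flux.

We consider
\begin{equation}\label{eq:law}
\diver_X G(U)=\sum_{j=0}^d\partial_jG_j(U)=0,\qquad X=(t,x),\quad \partial_0=\partial_t .
\end{equation}
The unknown takes values in an open set $\cO\subset\R^n$, and $G$ is a real analytic map into $n\times(1+d)$ matrices with columns $G_j$. Primes denote differentials with respect to $U$. An analytic row vector $Q=(Q_0,\dots,Q_d)$ is a \emph{companion} of $G$ if
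\begin{equation}\label{eq:mult}
Q_j'(U)=\cB(U)G_j'(U),\qquad j=0,\dots,d,
\end{equation}
for an analytic row vector $\cB$. Classical solutions then satisfy the \emph{companion law}
\begin{equation}\label{eq:comp}
\diver_XQ(U)=0.
\end{equation}
Weak solutions of \eqref{eq:law} and \eqref{eq:comp} are understood in the sense of distributions.

It is shown in \cite{GMS} that a weak solution in $B^\alpha_{3,\infty}$, $\alpha>1/3$, with essential range compact in $\cO$, satisfies \eqref{eq:comp}. This applies locally to every solution of class $C^\alpha$. Shocks show that the Besov exponent cannot be lowered, but they say nothing about continuous solutions. For the Burgers equation, for instance, continuity alone implies \eqref{eq:comp}, see \cite{Daf}. Our question is the following: \emph{which H\"older exponent is needed for \eqref{eq:comp}, and how can it be read off from $G$ and $Q$?}

We recall what is known. The convex integration scheme of De Lellis and Sz\'ekelyhidi \cite{DS}, improved in \cite{Is1,BDIS}, led to the exponent $1/3$ for the incompressible Euler system. This is due to Isett \cite{Is2} in three dimensions, to Buckmaster et al.\ \cite{BDSV} with prescribed energy, and to Giri and Radu \cite{GR} in two dimensions. Very recently Mao and Qu \cite{MQ} reached $1/3$ for the three-dimensional isentropic Euler system, after the exponent $1/7$ in \cite{GK}, and Giardi and Sz\'ekelyhidi \cite{GS} did so for incompressible magnetohydrodynamics. These proofs use tools tied to the equation, such as gluing of classical solutions, the Biot--Savart law or Kirchhoff's formula. Results for classes of systems give much less regularity. Isett and Vicol \cite{IV} obtained the exponent $1/9$ for planar active scalars with non-odd multiplier, Chen, Vasseur and Yu \cite{CVY} constructed continuous solutions of certain $2\times2$ systems, and the framework of \cite{BMT} concerns Lebesgue spaces.

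To state our hypotheses, write $\xi=(\omega,k)\in\R\times\R^d$ and put
\[
\cA(U,\xi)=\sum_j\xi_jG_j'(U),\qquad \cV=\operatorname{span}\{G(U)-G(V):U,V\in\cO\}.
\]
We assume that there are an analytic map $v\colon\cO\to\R^d$, an integer $m\ge1$ and a nonempty open cone $\Xi\subset\R^d\setminus\{0\}$ with the following properties. Here $U\in\cO$ and $k\in\Xi$ are arbitrary, and
\[
\xi(U,k)=(-v(U)\cdot k,\,k),\qquad \cK(U,k)=\ker\cA(U,\xi(U,k)).
\]
\begin{itemize}
\item[(H1)] $\det\cA(U,\xi)=(\omega+v(U)\cdot k)^mP(U,\xi)$ with $P$ polynomial in $\xi$. Moreover $P(U,\xi(U,k))\ne0$ and $\dim\cK(U,k)=m$.
\item[(H2)] $k\cdot v'(U)r=0$ for all $r\in\cK(U,k)$.
\item[(H3)] $\cV$ is spanned by the range of $G'(U)$ and the matrices $G''(U)[r,r]$ with $r\in\bigcup_{k\in\Xi}\cK(U,k)$.
\item[(H4)] $\{S\xi(U,k):S\in\cV\}=\R^n$, and the time columns $S_0$ of all $S\in\cV$ lie in the range of $G_0'(U)$.
\end{itemize}
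Conditions (H1) and (H2) describe a linearly degenerate family of waves carried by the velocity $v$, such as shear or entropy waves. We call the vectors $r\in\cK(U,k)$ \emph{convective}. Condition (H3) says that these waves detect all of the nonlinearity of $G$. The first half of (H4) excludes linear constraints on them. The second half is automatic when $G_0'$ is invertible.

\begin{thm}\label{thm:main}
Assume {\rm(H1)--(H4)} and let $Q$ be a companion of $G$.
\begin{itemize}
\item[(i)] If $\cB'(U)r=0$ for all $U\in\cO$ and all convective $r$ at $U$, then every continuous weak solution of \eqref{eq:law} satisfies \eqref{eq:comp}.
\item[(ii)] Otherwise, for every $\alpha<1/3$ there is a weak solution $U\in C^\alpha(\R\times\T^d;\cO)$ of \eqref{eq:law} which does not satisfy \eqref{eq:comp}.
\end{itemize}
\end{thm}

Together with \cite{GMS}, this shows that the critical H\"older exponent of a companion law is either $0$ or exactly $1/3$. Part (ii) follows from a more precise statement. Let $\T=\R/2\pi\mathbb Z$, let $\langle\cdot\rangle$ denote the mean over $\T^d$, and define the quadratic form
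\[
e_U(w)=\big(\cB'(U)w\big)\,G_0'(U)w .
\]

\begin{thm}\label{thm:profile}
Assume {\rm(H1)--(H4)}, and let $e_{\bar U}(r)>0$ for some $\bar U\in\cO$ and some convective $r$ at $\bar U$. Let $\alpha<1/3$, and let $E\colon\R\to[1,2]$ satisfy $|E^{(N)}|\le C^{N+1}N!^2$ for all $N$. Then for every sufficiently small $\varepsilon>0$ there is a weak solution $U\in C^\alpha(\R\times\T^d;\cO)$ of \eqref{eq:law} with
\[
\langle Q_0(U(t,\cdot))\rangle=Q_0(\bar U)+\varepsilon E(t)\qquad\text{for all }t\in\R .
\]
Moreover $\|U-\bar U\|_{C^\alpha}\to0$ as $\varepsilon\to0$.
\end{thm}

\begin{rem}
\begin{itemize}
\item If $G_0'$ is invertible and $Q_0$ has a positive definite Hessian in the conserved variables $G_0$, then $e_U$ is positive definite. For such an entropy the critical exponent is always $1/3$, and the total entropy can be made strictly decreasing.
\item Two profiles $E$ that agree for $t\le0$ give, for the same small $\varepsilon$, solutions that agree for $t\le-1$. Hence a decreasing total entropy does not imply uniqueness in $C^\alpha$.
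\item We do not treat the endpoint $\alpha=1/3$, nor the local entropy inequality. Two of the examples in \cite{GMS} fall outside our hypotheses: elastodynamics, and magnetohydrodynamics with a general magnetic field.
\end{itemize}
\end{rem}

The construction is an iteration of the type introduced in \cite{DS}, with phases transported by the flow as in \cite{Is1,BDIS} and plane waves as in \cite{IV}. A second harmonic corrector was also used in \cite{CVY}. From Cheskidov--Luo \cite{CL} and Giri--Radu \cite{GR} we take the idea of giving different waves disjoint supports, at the price of a linear corrector. The waves then follow the corrected flow, as in \cite{GR}; see also \cite{GS} for a scheme without Newton iteration.

In those works the supports are separated in time, so the corrector solves an evolution problem specific to the system. We separate them along a phase that oscillates in time and space and is close to the characteristic hyperplane $\omega+v\cdot k=0$, but not on it. The corrector is then given by a finite expansion of geometric optics, in the manner of \cite{Lax}, which uses only the algebra of the symbol. High order local inversion of the divergence goes back to \cite{Is1,BMNV}. We avoid mollification by propagating bounds on derivatives of all orders; factorial bounds of this kind appear in \cite{AV}.

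Section \ref{sec:aux} contains the notation and the auxiliary lemmas. The theorems are proved in Section \ref{sec:proof}, and the hypotheses are verified for several systems in Section \ref{sec:appl}.

\section{Notation and auxiliary estimates}\label{sec:aux}

\subsection{The symbol}
Differentiating \eqref{eq:mult} and using the symmetry of second derivatives, we get
\begin{equation}\label{eq:sym}
(\cB'w_1)\,G_j'w_2=(\cB'w_2)\,G_j'w_1\qquad\text{for all }w_1,w_2,j.
\end{equation}

\begin{lem}\label{lem:alg}
There is a matrix $\cN(U,\xi)$, analytic in $U$ and a homogeneous polynomial of degree $\ell=n-m$ in $\xi$, such that
\begin{equation}\label{eq:AN}
\cA\cN=\cN\cA=(\omega+v\cdot k)P\,\mathrm{Id}.
\end{equation}
At $\xi=\xi(U,k)$, $k\in\Xi$, the following hold.
\begin{itemize}
\item[(a)] The range of $\cN$ is $\cK(U,k)$.
\item[(b)] If $r\in\cK(U,k)$ and $S=\frac12G''[r,r]$, then $y=P^{-1}(\partial_\omega\cN)S\xi$ solves $\cA y=S\xi$.
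\item[(c)] If $e_U$ vanishes on $\cK(U,k)$, then so does $\cB'(U)$.
\end{itemize}
\end{lem}

\begin{proof}
At $\xi(U,k)$ every square submatrix of $\cA$ of order $n-1$ has corank at least $m-1$. Its determinant therefore vanishes there to order at least $m-1$ in $\omega$. Since $\Xi$ is open, the adjugate of $\cA$ is divisible by $(\omega+v\cdot k)^{m-1}$. The quotient is $\cN$.

Differentiating \eqref{eq:AN} in $\omega$ gives, at $\xi(U,k)$,
\begin{equation}\label{eq:dAN}
\cN G_0'+(\partial_\omega\cN)\cA=P\,\mathrm{Id}=G_0'\cN+\cA\,\partial_\omega\cN .
\end{equation}
We have $\cA\cN=0$, and $\cN G_0'r=Pr$ for $r\in\cK(U,k)$. This proves (a).

For (b), differentiate $\cN\cA=(\omega+v\cdot k)P\,\mathrm{Id}$ with respect to $U$ in the direction $r$, at fixed $\xi$, and apply the result to $r$. By (H2) we obtain $\cN S\xi=0$. Now apply the second identity in \eqref{eq:dAN} to $S\xi$.

For (c), let $r\in\cK(U,k)$ and $l=\cB'r$. By \eqref{eq:sym}, $l\cA=0$. By polarization and (a), $lG_0'\cN=0$. Hence $Pl=0$ by \eqref{eq:dAN}.
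\end{proof}

Fix $\bar U\in\cO$. For $k_j\in\Xi$ and $\mathbf f_j\in\R^n$, $j=1,\dots,J$, and for $(U,k)$ near $(\bar U,k_j)$, put
\[
r_j(U,k)=\cN(U,\xi(U,k))\mathbf f_j,\qquad S_j(U,k)=\tfrac12G''(U)[r_j,r_j],\qquad e_j(U,k)=\tfrac12e_U(r_j).
\]
By (H3) and Lemma \ref{lem:alg}(a) we can choose these data so that the linear map
\begin{equation}\label{eq:T}
T(U,\mathbf k)\colon\R^n\times\R^J\to\cV,\qquad (z,\gamma)\mapsto G'(U)z+\sum_j\gamma_jS_j(U,\mathbf k_j),
\end{equation}
is onto at $U=\bar U$, $\mathbf k=(k_1,\dots,k_J)$. By continuity and homogeneity we may take $k_j\in\mathbb Z^d$. Near this base point $T$ has the analytic right inverse $T^\dagger=T^\top(TT^\top)^{-1}$.

Under the assumptions of Theorem \ref{thm:profile} we also arrange that $e_1(\bar U,k_1)>0$. Then there are $\gamma_j^*>0$ with $\sum_j\gamma_j^*e_j(\bar U,k_j)=1$. By (H4) there is $z^*$ such that the constant matrix $S^*=T(z^*,\gamma^*)$, computed at the base point, has zero time column. The analytic function
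\[
a^*(U,\mathbf k)=(z^*,\gamma^*)+T^\dagger\big(S^*-T(z^*,\gamma^*)\big)
\]
satisfies $Ta^*=S^*$ and equals $(z^*,\gamma^*)$ at the base point.

We fix $r_0>0$ so small that all these functions are defined for $|U-\bar U|\le r_0$ and $|\mathbf k_j-k_j|\le r_0$, and that there:
\begin{itemize}
\item the $\gamma$-components of $a^*$ satisfy $\gamma_j\ge\gamma_j^*/2$ and $\sum_j\gamma_je_j\in[\frac12,2]$;
\item $P(U,\xi)\ne0$ and $\cV\xi=\R^n$ whenever $|\xi-\xi(U,\mathbf k_j)|\le r_0$.
\end{itemize}

\subsection{Bounds on all derivatives}
From now on $C$ denotes constants that depend only on the fixed data. They do not depend on the order of differentiation or on the large parameters introduced below. We write $\nabla$ for the spatial gradient and $\partial=(\partial_t,\nabla)$.

Let $Y$ be a finite family of vector fields. A \emph{word} of length $N$ is a product $W=Y_{i_1}\cdots Y_{i_N}$. We write $f=O(A)$ if
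\[
|Wf|\le C^{N+1}A\,N!^2\qquad\text{for all }N\ge0\text{ and all words of length }N.
\]

\begin{lem}\label{lem:calc}
\begin{itemize}
\item[(a)] If $f=O(A)$ and $g=O(A')$, then $fg=O(AA')$ and $Y_if=O(A)$. If $f=O(1)$ takes values in a fixed compact subset of the domain of an analytic function $F$, then $F(f)=O(1)$.
\item[(b)] Let $\widehat Y_i=\sum_jc_{ij}Y_j+c_{i0}$ with all $c_{ij}=O(1)$. If $f=O(A)$, then $|\widehat Y_{i_1}\cdots\widehat Y_{i_N}f|\le C^{N+1}AN!^2$.
\end{itemize}
\end{lem}

\begin{proof}
The first two claims follow from the Leibniz rule and $(N+1)!^2\le4^NN!^2$. In the chain rule for $WF(f)$, a partition $\pi$ of the $N$ letters contributes at most
\[
C^N|\pi|!\prod_{\beta\in\pi}|\beta|!^2\le C^NN!\,|\pi|!\prod_{\beta\in\pi}|\beta|!.
\]
Since $\sum_\pi|\pi|!\prod_\beta|\beta|!=2^{N-1}N!$, we obtain (a).

For (b), expand the product. Each operator either contributes its zeroth order term, or differentiates $f$ or one of the $N$ coefficients. Let $n_0,\dots,n_{N+1}$ count these $N+2$ possibilities. There are at most $C^NN!/\prod n_i!$ terms with given counts, and each is bounded by $C^{N+1}A\prod n_i!^2\le C^{N+1}AN!\prod n_i!$. There are at most $4^{N+1}$ choices of the counts.
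\end{proof}

Given a velocity field $v(X)$, let $D_t=\partial_t+v\cdot\nabla$. We write $f=O(A;\Lambda,M)$ when $f=O(A)$ for the family $\Lambda^{-1}\nabla$, $M^{-1}D_t$. Such a bound persists when $\Lambda$ or $M$ is increased. We record three consequences of Lemma \ref{lem:calc} for $f=O(A;\Lambda,M)$.
\begin{itemize}
\item If $v=O(1)$ and $M\le\Lambda$, then $\partial f=O(\Lambda A)$.
\item If $\tilde v-v=O(M/\Lambda)$, then $f=O(A;\Lambda,M)$ also with respect to $\tilde v$.
\item If $\nabla v=O(M)$, then $\langle f\rangle=O(A)$, because $\frac{d}{dt}\langle f\rangle=\langle(D_t+\diver_xv)f\rangle$.
\end{itemize}

\begin{lem}\label{lem:transport}
Let $\tau M\ge1$. On $[t_0-\tau,t_0+\tau]\times\T^d$ assume that $\nabla v$ and $L$ are $O(1/\tau;\Lambda,M)$ and that $h=O(A/\tau;\Lambda,M)$. If $D_tf=Lf+h$ and $f(t_0)=0$, then $f=O(A;\Lambda,M)$.
\end{lem}

\begin{proof}
After multiplying $\Lambda$ and $M$ by a constant, the bounds on $\nabla v$, $L$, $h$ hold with $C$ in place of $C^{N+1}$. For a spatial multi-index $\beta$,
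\begin{equation}\label{eq:commut}
D_t\nabla^\beta f=\nabla^\beta(Lf+h)-[\nabla^\beta,v\cdot\nabla]f .
\end{equation}
In the commutator at least one spatial derivative falls on $v$. When $N$ letters are distributed by the Leibniz rule on the right side, the weights add up to at most
\begin{equation}\label{eq:weights}
\sum_{i=0}^N\binom Ni i!^2(N-i)!^2+\sum_{i=1}^N\binom Ni(i-1)!^2(N-i+1)!^2\le3(N+1)N!^2 .
\end{equation}
Here we used $\sum_i\binom Ni^{-1}\le3$.

Let $f_N(t)=\max_{|\beta|\le N}\Lambda^{-|\beta|}|\beta|!^{-2}\|\nabla^\beta f(t)\|_\infty$. Integrating \eqref{eq:commut} along the flow gives
\[
f_N(t)\le\frac C\tau\Big|\int_{t_0}^t\big(A+(N+1)f_N\big)\,dt'\Big| .
\]
By Gronwall's lemma, $f_N\le C_1^{N+1}A$.

We claim that $|Wf|\le C_1^{N_1+1}C_2^{N_2}A\,N!^2$ for a word with $N_1$ spatial and $N_2$ material letters, $N=N_1+N_2$. We use induction on $N_2$. Write $W=W'(M^{-1}D_t)(\Lambda^{-1}\nabla)^\beta$ and apply $W'$ to \eqref{eq:commut}. In each resulting term $f$ carries at most $N_1$ spatial and at most $N_2-1$ material letters, and there is a factor $C/(\tau M)\le C$. By \eqref{eq:weights} with $N-1$ in place of $N$, the claim follows if $C_2$ is large.
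\end{proof}

\subsection{Oscillations}\label{sec:osc}
Let $\kappa$ be large and $M\le\Lambda$. In this subsection $O(\cdot)$ stands for $O(\cdot\,;\Lambda,M)$. Let $V(X)$ satisfy $|V-\bar U|\le r_0$, $V=O(1)$ and $\partial V=O(M)$, and let $v=v(V)$. Let $\theta$ satisfy $D_t\theta=0$, $\nabla\theta=O(1)$ and $|\nabla\theta-k_j|\le r_0$ for some $j$, with $\theta-k_j\cdot x$ periodic. We consider the phase
\[
\psi=\nu\theta+\mu t,\qquad \nu\in\mathbb N,\quad \nu\ge\kappa\Lambda,\quad 0\le\mu\le\nu/\kappa .
\]
Note that $\partial\psi=\nu\,\xi(V,\nabla\theta)+(\mu,0)$.

A \emph{profile} is a function $f(X,s)$ that is $2\pi$-periodic in $s$. For profiles we add $\partial_s$ to the family of vector fields that defines $O(\cdot)$. An \emph{oscillation} is a profile with mean zero in $s$. On oscillations $\partial_s$ is invertible, and its inverse preserves the bounds $O(A)$.

The derivatives of $f(X,\psi(X))$ correspond to the commuting operators $\bd_j=\partial_j+(\partial_j\psi)\partial_s$ on profiles. We write $\Div$ for the associated divergence. The material derivative corresponds to $D_t+\mu\partial_s$. By Lemma \ref{lem:calc}(b),
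\begin{equation}\label{eq:eval}
f=O(A)\quad\Longrightarrow\quad f(X,\psi)=O(A;\nu,\max\{\mu,M\}).
\end{equation}

Write $\cN=\sum\cN_\beta\xi^\beta$ and $P=\sum P_\beta\xi^\beta$, where $|\beta|=\ell$, and put $\cN(V,\bd)=\sum\cN_\beta(V)\bd^\beta$. The identity \eqref{eq:AN} gives
\begin{equation}\label{eq:factor}
\Div\big(G'(V)\cN(V,\bd)\varphi\big)=\sum_{|\beta|=\ell}\Big(P_\beta(V)(D_t+\mu\partial_s)+c_\beta\Big)\bd^\beta\varphi ,
\end{equation}
where $c_\beta=\sum_j\partial_j\big(G_j'(V)\cN_\beta(V)\big)=O(M)$. Thus, in this representation, the linearized system behaves like a transport equation to all orders.

\begin{lem}\label{lem:osc}
Fix $K\in\mathbb N$.
\begin{itemize}
\item[(a)] If $f=O(A)$ is an oscillation, then $|\langle f(X,\psi)\rangle|\le C\kappa^{-K}A$.
\item[(b)] If $Y=O(A)$ is a $\cV$-valued oscillation and $\Div Y=O(\nu A')$, then there is a $\cV$-valued oscillation $Z$ with $\Div Z=0$ and $Y-Z=O(A'+\kappa^{-K}A)$.
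\item[(c)] Let $\mu\ge\kappa M$, and let $F=O(A)$ be a $\cV$-valued oscillation. Then there are an oscillation $u=O(A\nu/\mu)$ and a $\cV$-valued oscillation $Z$ with $\Div Z=0$ such that
\[
G'(V)u+F=Z+O(\kappa^{-K}A\nu/\mu).
\]
\end{itemize}
The outputs in {\rm(b)} and {\rm(c)} are obtained from the inputs by operators that are local in $X$.
\end{lem}

\begin{proof}
Consider an operator $\cP=\sigma(X)\partial_s^i+\cP_1$ on oscillations, where $\sigma=O(L)$, $\sigma^{-1}=O(1/L)$, and $\cP_1$ maps $O(A)$ to $O(LA/\kappa)$. With $\mathcal T=\sigma^{-1}\partial_s^{-i}$ put
\[
\cP^\sharp=\sum_{j<K}(-\mathcal T\cP_1)^j\,\mathcal T.
\]
Then $\cP^\sharp$ maps $O(A)$ to $O(A/L)$, and both $\cP\cP^\sharp-\mathrm{Id}$ and $\cP^\sharp\cP-\mathrm{Id}$ map $O(A)$ to $O(\kappa^{-K}A)$.

This applies to $\cP=\pi(\bd)$ for any homogeneous polynomial $\pi$ of degree $i$ such that $|\pi(\partial\psi/\nu)|$ is bounded below. Indeed, one takes $\sigma=\pi(\partial\psi)$ and $L=\nu^i$, and each remaining term gains a factor $\Lambda/\nu\le1/\kappa$.

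(a) Take $\pi(\xi)=|k|^2$. Then $f(X,\psi)$ is a spatial Laplacian up to an error of size $C\kappa^{-K}A$.

(b) Let $\Sigma(\xi)\colon\cV\to\R^n$ be the map $S\mapsto S\xi$. Put $\pi=\det(\Sigma\Sigma^\top)$ and $\mathcal R=\Sigma^\top\operatorname{adj}(\Sigma\Sigma^\top)$. These are homogeneous polynomials of degrees $2n$ and $2n-1$, and $\Sigma\mathcal R=\pi\,\mathrm{Id}$. By the choice of $r_0$, $\pi(\partial\psi/\nu)$ is bounded below. With $\cP=\pi(\bd)$ define
\[
\Phi=\cP^\sharp Y,\qquad Z=\cP\Phi-\mathcal R(\bd)\Div\Phi .
\]
Then $Z$ is $\cV$-valued, $\Div Z=0$, and $\cP\Phi=Y+O(\kappa^{-K}A)$. Consequently $\cP\Div\Phi=O(\nu(A'+\kappa^{-K}A))$. Since $\Div\Phi=O(\nu^{1-2n}A)$, applying $\cP^\sharp$ gives $\Div\Phi=O(\nu^{1-2n}(A'+\kappa^{-K}A))$. This proves (b).

(c) Let $\cP$ be the operator in \eqref{eq:factor}. It has the required form with $\sigma=\mu P(V,\partial\psi)$, $i=\ell+1$ and $L=\mu\nu^\ell$, because each remaining term gains $\Lambda/\nu$ or $M/\mu$. Put $u=-\cN(V,\bd)\cP^\sharp\Div F$. Then $u=O(A\nu/\mu)$ and $\Div(G'(V)u+F)=O(\kappa^{-K}\nu A)$. Now apply (b).
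\end{proof}

\section{The proof of the main results}\label{sec:proof}

\subsection{The inductive step}
We work under the assumptions of Theorem \ref{thm:profile}, with $0<\alpha<1/3$. Let $b=1+\min\{\alpha,(1-3\alpha)/10\}$. For large $\Lambda_0$ define
\[
\Lambda_q=\Lambda_0^{b^q},\quad \delta_q=\Lambda_q^{-\alpha},\quad M_q=\delta_q\Lambda_q,\quad \Theta_q=\Lambda_{q+1}/\Lambda_q,\quad \kappa_q=\Theta_q^{(1-3\alpha)/10}.
\]
We use smooth pairs $(U,R)$ on $\R\times\T^d$, with $R$ taking values in $\cV$, that solve
\begin{equation}\label{eq:sub}
\diver_X(G(U)+R)=0 .
\end{equation}
By \eqref{eq:mult} every such pair satisfies
\begin{equation}\label{eq:defect}
\diver_X\big(Q(U)+\cB(U)R\big)=\sum_j\big(\cB'(U)\partial_jU\big)R_j .
\end{equation}
Put
\[
\Gamma(t)=Q_0(\bar U)+\delta_1^2E(t)-\big\langle Q_0(U)+\cB(U)R_0\big\rangle .
\]
We say that the pair is \emph{of level $q$} if $\frac12\delta_{q+1}^2\le\Gamma\le2\delta_{q+1}^2$ and
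\begin{equation}\label{eq:level}
|W\nabla U|+|WD_tU|\le M_qN!^2,\qquad |WR|\le\kappa_q^{-1}\delta_{q+1}^2N!^2
\end{equation}
for all words $W$ of length $N\ge0$ in $\Lambda_q^{-1}\nabla$ and $M_q^{-1}D_t$. Here $D_t=\partial_t+v(U)\cdot\nabla$.

\begin{prop}\label{prop:step}
Let $\Lambda_0$ be sufficiently large. If $(U,R)$ is of level $q$ and $|U-\bar U|\le r_0/2$, then there is a pair $(U^+,R^+)$ of level $q+1$ with
\[
|U^+-U|+\Lambda_{q+1}^{-1}|\partial(U^+-U)|\le C\delta_{q+1}.
\]
Neither $C$ nor the lower bound for $\Lambda_0$ depends on $q$.
\end{prop}

\begin{proof}
We drop the index $q$ and put
\[
\rho=\delta_{q+1}^2=\delta^2\Theta^{-2\alpha},\qquad \eta=\rho\,\Theta^{-2\alpha}\kappa^{-3},\qquad \tau=(\kappa M)^{-1}.
\]
The number $\eta$ will be the size of all errors. The choice of $b$ gives
\begin{equation}\label{eq:par}
\delta\le\Theta^{-1}=\Theta^{-3\alpha}\kappa^{-10},\qquad \Lambda^{-1}\le\eta\le\kappa^{-2}\delta_{q+2}^2,\qquad M\rho\ge1 .
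\end{equation}
We fix $K$, depending only on $\alpha$, such that $\kappa^{-K}\le\Lambda^{-1}$. Then all terms containing $\kappa^{-K}$ below are $O(\eta)$. By \eqref{eq:level}, $U=O(1;\Lambda,M)$ and $\partial U=O(M;\Lambda,M)$.

All cutoff functions are obtained from fixed functions of Gevrey class $2$. Let $t_p=p\tau$ for $p\in\mathbb Z$. Choose $\chi_p(t)$ supported in $|t-t_p|\le2\tau/3$ with $\sum_p\chi_p^2=1$. Choose $0\le\tilde\chi_p(t)\le1$ compactly supported in $|t-t_p|<\tau$ and equal to $1$ on $\operatorname{supp}\chi_p$. Finally, choose nonnegative periodic functions $g_0(s),\dots,g_J(s)$ with pairwise disjoint supports, such that each $g_j^2$ has mean $1$.

\medskip\noindent\emph{Step 1. Decomposition of the error.}
In this step $O(\cdot)=O(\cdot\,;\Lambda,\kappa M)$. For $|t-t_p|\le\tau$ let $\theta_{jp}$ solve
\[
D_t\theta_{jp}=0,\qquad\theta_{jp}(t_p,x)=k_j\cdot x .
\]
Since $D_t\nabla\theta_{jp}=-(\nabla v)^\top\nabla\theta_{jp}$, Lemma \ref{lem:transport} gives $\nabla\theta_{jp}-k_j=O(\kappa^{-1})$. Write $\mathbf k_p=(\nabla\theta_{jp})_j$, and let $S_{jp}$ and $e_{jp}$ be the values of $S_j$ and $e_j$ at $(U,\nabla\theta_{jp})$. Define
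\[
(z_p,\gamma_{1p},\dots,\gamma_{Jp})=c(t)\,a^*(U,\mathbf k_p)+T^\dagger(U,\mathbf k_p)R ,
\]
where $c(t)$ is determined by
\begin{equation}\label{eq:c}
\Big\langle\sum_{j,p}\chi_p^2\gamma_{jp}e_{jp}\Big\rangle=\Gamma-\delta_{q+2}^2 .
\end{equation}
The left side equals $m_1(t)c(t)+m_0(t)$ with $m_1=O(1)$, $\frac12\le m_1\le2$ and $m_0=O(\rho/\kappa)$. By \eqref{eq:defect} and $M\rho\ge1$ we have $\frac d{dt}\Gamma=O(M\rho)$, so $\Gamma=O(\rho)$. Hence $c=O(\rho)$ and $c\ge\rho/5$. It follows that $\gamma_{jp}\ge\rho/C$ and $\sqrt{\gamma_{jp}}=O(\delta_{q+1})$. With $z=\sum_p\chi_p^2z_p=O(\rho)$ we obtain
\begin{equation}\label{eq:dec}
R+cS^*=G'(U)z+\sum_{j,p}\chi_p^2\gamma_{jp}S_{jp}.
\end{equation}
The matrix $c(t)S^*$ is divergence free, because the time column of $S^*$ vanishes.

\medskip\noindent\emph{Step 2. Amplitudes with disjoint supports.}
Define the phases
\[
\psi_p=\begin{cases}\lceil\kappa\Lambda\rceil\theta_{1p}+\kappa^5Mt,&p\text{ even},\\ \lceil\kappa^2\Lambda\rceil\theta_{1p}+\kappa^6Mt,&p\text{ odd}.\end{cases}
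\]
For even $p$ let $h_p(t,s)$ be the function $1-\tilde\chi_p(t)+\tilde\chi_p(t)g_0(s)$, divided by its root mean square in $s$. The divisor is at least $1/\sqrt2$. Put $H=h_p(t,\psi_p)$ for $|t-t_p|\le\tau$, $p$ even. This defines a smooth function on $\R\times\T^d$, and $H=O(1;\kappa\Lambda,\kappa^5M)$ by \eqref{eq:eval}. Set
\[
a_{jp}=\begin{cases}\chi_p\sqrt{\gamma_{jp}}\;g_j(\psi_p),&p\text{ even},\\ \chi_p\sqrt{\gamma_{jp}}\;g_j(\psi_p)\,H,&p\text{ odd},\end{cases}\qquad j=1,\dots,J.
\]
These functions have pairwise disjoint supports. This is clear for equal $p$ and for $|p-p'|\ge2$. For neighbouring indices it holds because $H=g_0(\psi_p)$ on $\operatorname{supp}\chi_p$ when $p$ is even.

Let $\mathcal S=\sum_{j,p}a_{jp}^2S_{jp}$. Then
\begin{equation}\label{eq:lam}
\mathcal S=\sum_{j,p}\chi_p^2\gamma_{jp}S_{jp}+\sum_pF_p(X,\psi_p),
\end{equation}
where
\begin{align*}
F_p&=\chi_p^2\sum_j\gamma_{jp}S_{jp}\,(g_j^2(s)-1)+(h_p^2(t,s)-1)\sum_{j,\;p'\text{ odd}}\chi_{p'}^2\gamma_{jp'}S_{jp'}&&(p\text{ even}),\\
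F_p&=H^2\chi_p^2\sum_j\gamma_{jp}S_{jp}\,(g_j^2(s)-1)&&(p\text{ odd}).
\end{align*}
Each $F_p$ is a $\cV$-valued oscillation supported in $|t-t_p|<\tau$. It is $O(\rho;\Lambda,\kappa M)$ for even $p$ and $O(\rho;\kappa\Lambda,\kappa^5M)$ for odd $p$. Since $\kappa^5\delta\le1$, in both cases the phase $\psi_p$ satisfies the assumptions of Lemma \ref{lem:osc}(c).

The identity \eqref{eq:lam} also holds with $e_{jp}$ in place of $S_{jp}$. Therefore Lemma \ref{lem:osc}(a) and \eqref{eq:c} give
\begin{equation}\label{eq:en}
\Big|\Big\langle\sum_{j,p}a_{jp}^2e_{jp}\Big\rangle-\Gamma+\delta_{q+2}^2\Big|\le C\eta .
\end{equation}

\medskip\noindent\emph{Step 3. The corrected background.}
Let $u_p$ and $Z_p$ be given by Lemma \ref{lem:osc}(c) for $F_p$, with $V=U$. Put
\[
\tU=U+z+\sum_pu_p(X,\psi_p),\qquad Z^{(1)}=\sum_pZ_p(X,\psi_p),
\]
and
\[
\tL=\kappa^2\Lambda,\qquad\tM=\kappa^6M,\qquad\zeta=\frac{\rho}{\kappa^4\delta}=\delta\,\Theta^{-2\alpha}\kappa^{-4}.
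\]
In this step $O(\cdot)=O(\cdot\,;\tL,\tM)$. We have $a_{jp}=O(\delta_{q+1})$ and $\tU-U=O(\zeta)$, since $\rho\le\zeta$. By \eqref{eq:par},
\begin{equation}\label{eq:zeta}
\zeta^2\le\eta,\qquad \zeta\le\eta/\rho,\qquad \zeta\tL\le M,\qquad \tau\zeta\tL=\eta/\rho .
\end{equation}
Taylor's formula, \eqref{eq:dec} and \eqref{eq:lam} yield
\begin{equation}\label{eq:first}
G(\tU)-G(U)=R+cS^*-\mathcal S+Z^{(1)}+O(\eta).
\end{equation}

Let $\tilde v=v(\tU)$ and $\widetilde D_t=\partial_t+\tilde v\cdot\nabla$. By \eqref{eq:zeta}, $\partial\tU=O(M)$ and $\tilde v-v=O(\tM/\tL)$. Hence all the preceding bounds, read as $O(\cdot\,;\tL,\tM)$, also hold with respect to $\tilde v$. We use this velocity from now on.

Let $\widetilde D_t\tilde\theta_{jp}=0$ and $\tilde\theta_{jp}(t_p,x)=k_j\cdot x$. The difference $f=\nabla\tilde\theta_{jp}-\nabla\theta_{jp}$ vanishes at $t_p$ and satisfies
\[
\widetilde D_tf=-(\nabla\tilde v)^\top f-(\nabla(\tilde v-v))^\top\nabla\theta_{jp}-((\tilde v-v)\cdot\nabla)\nabla\theta_{jp}.
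\]
The last two terms are $O(\zeta\tL)$. Lemma \ref{lem:transport} and \eqref{eq:zeta} give $f=O(\eta/\rho)$. Denoting by a tilde the values of $r_j$, $S_j$, $e_j$ at $(\tU,\nabla\tilde\theta_{jp})$, we conclude that
\begin{equation}\label{eq:mism}
\widetilde S_{jp}-S_{jp}=O(\eta/\rho),\qquad \tilde e_{jp}-e_{jp}=O(\eta/\rho).
\end{equation}

\medskip\noindent\emph{Step 4. The waves.}
Let $\lambda=\lceil\Lambda_{q+1}/\kappa\rceil$. By \eqref{eq:par}, $\lambda\ge\kappa\tL$ and
\begin{equation}\label{eq:three}
\delta_{q+1}\tM/\lambda\le\rho\,\Theta^{\alpha-1}\kappa^7=\eta,\qquad \rho\tL/\lambda\le\rho\,\kappa^3\Theta^{-1}\le\eta,\qquad \delta_{q+1}^3\le\eta .
\end{equation}
We fix $(j,p)$, omit these indices, and use Section \ref{sec:osc} with $V=\tU$, the scales $\tL,\tM$ and the phase $\lambda\tilde\theta$. Thus $\mu=0$. Define the oscillation
\[
w=\cN(\tU,\bd)\big(\sqrt2\,\lambda^{-\ell}a\,\mathbf f\,\partial_s^{-\ell}\cos s\big)=\sqrt2\,a\,\tilde r\cos s+O(\delta_{q+1}\tL/\lambda).
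\]
By \eqref{eq:factor}, $\Div(G'(\tU)w)=O(\delta_{q+1}\tM)$. By Lemma \ref{lem:osc}(b) and \eqref{eq:three}, $G'(\tU)w$ differs by $O(\eta)$ from a divergence free $\cV$-valued oscillation. Furthermore,
\[
\tfrac12G''(\tU)[w,w]=a^2\widetilde S\,(1+\cos2s)+O(\eta).
\]

To remove the second harmonic, let $y=O(1)$ be given by Lemma \ref{lem:alg}(b). Then $(\widetilde S-G'(\tU)y)\,\partial\tilde\theta=0$. Put $\hat w=-a^2y\cos2s$. The oscillation
\[
Y=G'(\tU)\hat w+a^2\widetilde S\cos2s=a^2\big(\widetilde S-G'(\tU)y\big)\cos2s
\]
satisfies $\Div Y=O(\rho\tL)$, since the term containing $\partial_s$ vanishes. Hence $Y$ also differs by $O(\eta)$ from a divergence free $\cV$-valued oscillation.

Now define
\[
U^+=\tU+\sum_{j,p}(w_{jp}+\hat w_{jp})(X,\lambda\tilde\theta_{jp}).
\]
The summands have disjoint supports. Let $Z^{(2)}$ be the sum of the divergence free oscillations just found, each evaluated at its phase. Taylor's formula, \eqref{eq:mism} and \eqref{eq:three} give
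\begin{equation}\label{eq:second}
G(U^+)-G(\tU)=\mathcal S+Z^{(2)}+O(\eta;\lambda,\tM).
\end{equation}

\medskip\noindent\emph{Step 5. The new error.}
Define
\[
R^+=G(U)-G(U^+)+R+cS^*+Z^{(1)}+Z^{(2)} .
\]
It takes values in $\cV$, and $(U^+,R^+)$ solves \eqref{eq:sub}. By \eqref{eq:first} and \eqref{eq:second}, $R^+=O(\eta;\lambda,\tM)$.

Also $U^+-\tU=O(\delta_{q+1};\lambda,\tM)$. Since $\zeta\le\delta_{q+1}$, this gives the bound on $U^+-U$ in the statement.

Both $\tM$ and $\delta_{q+1}\lambda$ are at most $2M_{q+1}/\kappa$. We may therefore pass from the velocity $\tilde v$ to $v(U^+)$ at the scales $\Lambda_{q+1}/\kappa$, $M_{q+1}/\kappa$. At these scales
\[
\partial U^+=O(M_{q+1}/\kappa),\qquad R^+=O(\kappa^{-2}\delta_{q+2}^2).
\]
The material derivative of $U^+$ is then $O(M_{q+1}/\kappa)$ as well. For a word of length $N$ at level $q+1$, these bounds carry the additional factor $(C/\kappa)^N$. Since $\kappa_{q+1}=\kappa^b$ and $b<2$, the inequalities \eqref{eq:level} hold at level $q+1$ when $\Lambda_0$ is large.

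\medskip\noindent\emph{Step 6. The companion quantity.}
Here $O(\cdot)$ denotes a pointwise bound. By \eqref{eq:mult},
\[
Q_0(V+w)-Q_0(V)=\cB(V)\big(G_0(V+w)-G_0(V)\big)+\tfrac12e_V(w)+O(|w|^3).
\]
We apply this from $U$ to $\tU$ and from $\tU$ to $U^+$, and insert \eqref{eq:first} and \eqref{eq:second}. Recall that $S_0^*=0$, and note that $(\cB(\tU)-\cB(U))\mathcal S=O(\zeta\rho)=O(\eta)$. Using \eqref{eq:mism} we find
\begin{align*}
Q_0(U^+)={}&Q_0(U)+\cB(U)R_0+\sum_{j,p}a_{jp}^2e_{jp}\\
&+\cB(U)Z^{(1)}_0+\cB(\tU)Z_0^{(2)}+\sum_{j,p}a_{jp}^2\tilde e_{jp}\cos(2\lambda\tilde\theta_{jp})+O(\eta).
\end{align*}
By Lemma \ref{lem:osc}(a), the terms in the second line have spatial mean $O(\eta)$. Together with \eqref{eq:en} and $R^+=O(\eta)$, this gives $\Gamma^+=\delta_{q+2}^2+O(\eta)$. In view of \eqref{eq:par}, the new pair is of level $q+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}
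Given $\varepsilon$, choose $\Lambda_0$ so that $\delta_1^2=\varepsilon$. The pair $(\bar U,0)$ is of level $0$. For small $\varepsilon$ we have $C\sum_{q\ge1}\delta_q\le r_0/2$, so Proposition \ref{prop:step} can be iterated. We obtain pairs $(U^{(q)},R^{(q)})$ of level $q$ for all $q$. By interpolation, for $\beta<\alpha$,
\[
\sum_q\|U^{(q+1)}-U^{(q)}\|_{C^\beta}\le C\sum_q\Lambda_{q+1}^{\beta-\alpha},
\]
and the right side is finite and tends to zero with $\varepsilon$. Hence $U^{(q)}$ converges in $C^\beta$, while $R^{(q)}$ and $\Gamma^{(q)}$ tend to zero uniformly. The limit is a weak solution with the prescribed mean of $Q_0$. Since $\beta<\alpha<1/3$ were arbitrary, the theorem follows. \qed

The new pair at time $t$ depends only on the old pair and on $E$ within a distance $C/(\kappa_qM_q)$ of $t$. These distances add up to less than $1$ for small $\varepsilon$. This proves the remark on non-uniqueness in the introduction.

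\subsection{Proof of Theorem \ref{thm:main}}
In case (ii), Lemma \ref{lem:alg}(c) gives $\bar U$ and a convective $r$ with $e_{\bar U}(r)\neq0$. After changing the sign of $Q$ if necessary, we apply Theorem \ref{thm:profile} with a nonconstant $E$. A periodic solution of \eqref{eq:comp} would have constant $\langle Q_0(U)\rangle$, so \eqref{eq:comp} fails.

Assume now that we are in case (i). Let $U$ be a continuous weak solution. We work near a point $X_0$ and put $\bar U=U(X_0)$. Take the analytic vector fields $r_j(V)=r_j(V,k_j)$ associated with \eqref{eq:T}, and put
\[
\widehat S_j(V)=G''(V)[r_j,r_j]+G'(V)(r_j'r_j)\in\cV .
\]
We claim that
\begin{equation}\label{eq:kill}
(\cB'(V)w)\,\widehat S_j(V)=0\qquad\text{for all }w\in\R^n .
\end{equation}
Indeed, $\cB'r_j=0$ and \eqref{eq:sym} imply $(\cB'w)\,G'r_j=0$ for all $w$. Differentiating this identity along $r_j$, we get
\[
\cB''[w,r_j]\,G'r_j+(\cB'w)\,\widehat S_j=0 .
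\]
Differentiating $\cB'r_j=0$ along $w$ gives $\cB''[w,r_j]=-\cB'(r_j'w)$. Hence the first term vanishes, and \eqref{eq:kill} follows.

Since \eqref{eq:T} is onto, the map $(V,\gamma)\mapsto G(V)+\sum_j\gamma_j\widehat S_j(V)$ into $G(\bar U)+\cV$ is a submersion at $(\bar U,0)$. By the implicit function theorem there are smooth functions $\widehat V(V,Y)$ and $\gamma(V,Y)$, defined for $V$ near $\bar U$ and small $Y\in\cV$, such that
\[
G(\widehat V)+\sum_j\gamma_j\widehat S_j(\widehat V)=G(V)+Y,\qquad \widehat V(V,0)=V,\qquad\gamma(V,0)=0 .
\]
Let $[\,\cdot\,]_\varepsilon$ denote mollification in $X$. We insert $V=[U]_\varepsilon$ and the commutator $Y=[G(U)]_\varepsilon-G([U]_\varepsilon)$. The latter lies in $\cV$ and tends to zero uniformly near $X_0$. We obtain smooth functions $\widehat V_\varepsilon\to U$ and $R_\varepsilon=\sum_j\gamma_j\widehat S_j(\widehat V_\varepsilon)\to0$ with
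\[
G(\widehat V_\varepsilon)+R_\varepsilon=[G(U)]_\varepsilon .
\]
This pair solves \eqref{eq:sub}. By \eqref{eq:defect} and \eqref{eq:kill},
\[
\diver_X\big(Q(\widehat V_\varepsilon)+\cB(\widehat V_\varepsilon)R_\varepsilon\big)=0 .
\]
Letting $\varepsilon\to0$ we obtain \eqref{eq:comp} near $X_0$. \qed

\section{Applications}\label{sec:appl}

Throughout this section $d\ge2$ and $\Xi=\R^d\setminus\{0\}$. Hats denote the components of a vector $r$. In all the examples $v$ is the velocity of the fluid. Condition (H3) does not depend on the choice of variables $U$, since a change of variables alters $G''[r,r]$ by an element of the range of $G'$.

\subsection{Incompressible Euler system}
Here $U=(p,u)$ and
\[
G=\begin{pmatrix}0&u^\top\\u&u\otimes u+p\,\mathrm{Id}\end{pmatrix},\qquad \det\cA=-(\omega+u\cdot k)^{d-1}|k|^2 .
\]
The convective vectors are given by $\hat p=0$, $\hat u\cdot k=0$. This proves (H1) and (H2).

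The space $\cV$ consists of the symmetric matrices with vanishing upper left entry, which gives (H4). The range of $G'$ supplies the first row, and the matrices $\hat u\otimes\hat u$ span the spatial block. This gives (H3).

For the kinetic energy, $\cB=(p-\frac12|u|^2,u)$ and $e_U(r)=|\hat u|^2$. Thus Theorem \ref{thm:profile} yields the negative part of Onsager's conjecture \cite{Is2,BDSV,GR} in every dimension, with prescribed energy.

\subsection{Compressible Euler system}
In the barotropic case, with an analytic pressure law and $p'(\varrho)>0$,
\[
G=\begin{pmatrix}\varrho&\varrho u^\top\\\varrho u&\varrho u\otimes u+p(\varrho)\mathrm{Id}\end{pmatrix}.
\]
Up to a nonzero factor, $\det\cA=(\omega+u\cdot k)^{d-1}((\omega+u\cdot k)^2-p'|k|^2)$. The convective vectors are given by $\hat\varrho=0$, $\hat u\cdot k=0$. Now $\cV$ is the space of all symmetric matrices, and (H1)--(H4) follow as before. The energy is a strictly convex entropy, so its critical exponent is $1/3$; compare \cite{MQ}.

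For a polytropic gas with adiabatic exponent $\gamma>1$, take $U=(\varrho,u,p)$. The matrix $G$ consists of the symmetric block above, which we call $\mathsf T$, and of the energy row
\[
\mathsf J=(\mathcal E,(\mathcal E+p)u),\qquad \mathcal E=\tfrac12\varrho|u|^2+p/(\gamma-1).
\]
Here $m=d$, and the convective vectors are given by $\hat p=0$, $\hat u\cdot k=0$. By Galilean invariance it suffices to check (H3) and (H4) at $u=0$. Modulo the range of $G'$, a pair $(\mathsf T,\mathsf J)$ is determined by
\[
\text{the trace free part of }(\mathsf T_{ij}),\qquad \mathsf J_0-\frac{\sum_i\mathsf T_{ii}}{d(\gamma-1)},\qquad \mathsf J_i-h\mathsf T_{0i},
\]
where $1\le i,j\le d$ and $h=\gamma p/((\gamma-1)\varrho)$. For $\frac12G''[r,r]$ these quantities are
\[
\varrho\Big(\hat u\otimes\hat u-\frac{|\hat u|^2}d\mathrm{Id}\Big),\qquad \varrho|\hat u|^2\Big(\frac12-\frac1{d(\gamma-1)}\Big),\qquad -h\hat\varrho\,\hat u .
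\]
They span the quotient if $\gamma\ne1+2/d$. If $\gamma=1+2/d$, the second quantity vanishes on all of $\cV$, and the other two are still arbitrary. So (H3) holds in both cases, and (H4) follows from this description of $\cV$. Hence $1/3$ is the critical exponent for the conservation of the physical entropy.

\subsection{Relativistic fluids}
Let $\mathsf u=(\sqrt{1+|w|^2},w)$, let $\mathsf g$ be the Minkowski metric, and let $p=c^2\epsilon$ with $0<c\le1$. We take $U=(\epsilon,w)$ with $\epsilon>0$, and
\[
G=(\epsilon+p)\,\mathsf u\otimes\mathsf u+p\,\mathsf g^{-1},\qquad Q=-\epsilon^{1/(1+c^2)}\mathsf u .
\]
The entropy balance for such flows was studied in \cite{ED}. Up to a nonzero factor,
\[
\det\cA=(\mathsf u\cdot\xi)^{d-1}\big((\mathsf u\cdot\xi)^2-c^2|\xi_\perp|^2\big),
\]
where $\xi_\perp$ is the part of $\xi$ that is $\mathsf g$-orthogonal to $\mathsf u$. In particular $G_0'$ is invertible. The convective vectors are given by $\hat\epsilon=0$ and $\hat{\mathsf u}\cdot\xi=0$, which proves (H1) and (H2).

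By Lorentz invariance we check the remaining conditions at $w=0$. Modulo the range of $G'$, a symmetric matrix $\mathsf T$ is determined by $\mathsf T_{ij}-c^2\mathsf T_{00}\delta_{ij}$. For $\frac12G''[r,r]$ this equals
\[
(\epsilon+p)\big(\hat w\otimes\hat w-c^2|\hat w|^2\mathrm{Id}\big).
\]
If $c^2\ne1/d$, these matrices span all symmetric matrices. In the conformal case $c^2=1/d$ they span the trace free ones, but then the elements of $\cV$ are trace free with respect to $\mathsf g$. In both cases (H3) and (H4) hold. At $w=0$ one computes $e_U(r)=\epsilon^{1/(1+c^2)}|\hat w|^2$. Thus the critical exponent is $1/3$ for every $c$, including the radiation fluid.

\subsection{Flows in porous media}
For $d=2$ and $a\in\R$, consider Darcy's law with the viscosity $1+a\varrho$:
\[
\partial_t\varrho+\diver_x(\varrho u)=0,\qquad\diver_xu=0,\qquad \operatorname{curl}_x\big((1+a\varrho)u+\varrho\,\mathbf e_2\big)=0 .
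\]
Let $\cO$ be a small ball around $(\varrho,u)=0$. We have $\det\cA=\pm(1+a\varrho)(\omega+u\cdot k)|k|^2$, and the convective vectors are given by
\[
\hat u=-\hat\varrho\,\frac{k^\perp\cdot(au+\mathbf e_2)}{(1+a\varrho)|k|^2}\,k^\perp .
\]
The flux is an injective linear function of $(\varrho,u,\varrho u)$, so $\cV\cong\R^5$, and (H4) is checked directly. The vectors $\hat\varrho\,\hat u$ span $\R^2$, which gives (H3).

For analytic $f$, the companion $Q=f(\varrho)(1,u)$ has $\cB=(f',f-\varrho f',0)$ and $e_U(r)=f''(\varrho)\hat\varrho^2$. Its critical exponent is therefore $1/3$ unless $f$ is affine.

For $a=0$ this is the incompressible porous media equation. The substitution $x\mapsto x+\int_0^t\langle u+\varrho\mathbf e_2\rangle\,dt'$, with the corresponding change of $u$, makes the pressure periodic and preserves the H\"older class. We obtain the range of exponents asked for in \cite{IV}.

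\subsection{Further examples}
Planar compressible magnetohydrodynamics with a magnetic field $B$ normal to the plane is obtained from the barotropic system by adding $\partial_tB+\diver_x(Bu)=0$ and replacing $p$ by $p+B^2/2$. The convective vectors satisfy $\hat u\cdot k=0$ and $p'\hat\varrho+B\hat B=0$. At $u=0$ they produce the stresses $\varrho\,\hat u\otimes\hat u$ and the relative fluxes $(\hat B-B\hat\varrho/\varrho)\hat u$. Hence (H1)--(H4) hold as for the polytropic gas, and the critical exponent of the energy is $1/3$.

Case (i) of Theorem \ref{thm:main} occurs also with nonconstant $\cB$. It suffices to adjoin to one of the systems above a linear symmetric system for which the covectors $\xi(U,k)$ are not characteristic, and to take the quadratic energy of that system as $Q_0$.

\begin{thebibliography}{99}

\bibitem{AV} S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE}, 11, 2025.

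\bibitem{BGSTW} C.~Bardos, P.~Gwiazda, A.~\'Swierczewska-Gwiazda, E.~S. Titi, and E.~Wiedemann. On the extension of Onsager's conjecture for general conservation laws. \emph{J. Nonlinear Sci.}, 29:501--510, 2019.

\bibitem{BMT} D.~W. Boutros, S.~Markfelder, and E.~S. Titi. A generalized framework for $L^r$ convex integration and its application to geophysical models. arXiv:2606.12192, 2026.

\bibitem{BDIS} T.~Buckmaster, C.~De~Lellis, P.~Isett, and L.~Sz\'ekelyhidi, Jr. Anomalous dissipation for $1/5$-H\"older Euler flows. \emph{Ann. of Math. (2)}, 182:127--172, 2015.

\bibitem{BDSV} T.~Buckmaster, C.~De~Lellis, L.~Sz\'ekelyhidi, Jr., and V.~Vicol. Onsager's conjecture for admissible weak solutions. \emph{Comm. Pure Appl. Math.}, 72:229--274, 2019.

\bibitem{BMNV} T.~Buckmaster, N.~Masmoudi, M.~Novack, and V.~Vicol. \emph{Intermittent convex integration for the 3D Euler equations}. Princeton University Press, 2023.

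\bibitem{CVY} R.~M. Chen, A.~F. Vasseur, and C.~Yu. Nonuniqueness for continuous solutions to 1D hyperbolic systems. arXiv:2407.02927, 2024.

\bibitem{CL} A.~Cheskidov and X.~Luo. $L^2$-critical nonuniqueness for the 2D Navier--Stokes equations. \emph{Ann. PDE}, 9, 2023.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{Daf} C.~M. Dafermos. Continuous solutions for balance laws. \emph{Ric. Mat.}, 55:79--91, 2006.

\bibitem{DS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. Dissipative continuous Euler flows. \emph{Invent. Math.}, 193:377--407, 2013.

\bibitem{Ey} G.~L. Eyink. Energy dissipation without viscosity in ideal hydrodynamics. I. \emph{Phys. D}, 78:222--240, 1994.

\bibitem{ED} G.~L. Eyink and T.~D. Drivas. Cascades and dissipative anomalies in relativistic fluid turbulence. \emph{Phys. Rev. X}, 8:011023, 2018.

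\bibitem{GS} M.~Giardi and L.~Sz\'ekelyhidi, Jr. Onsager's conjecture for ideal magnetohydrodynamics. arXiv:2609.19506, 2026.

\bibitem{GK} V.~Giri and H.~Kwon. On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations. \emph{Arch. Ration. Mech. Anal.}, 245, 2022.

\bibitem{GR} V.~Giri and R.-O. Radu. The Onsager conjecture in 2D: a Newton--Nash iteration. \emph{Invent. Math.}, 238:691--768, 2024.

\bibitem{GMS} P.~Gwiazda, M.~Mich\'alek, and A.~\'Swierczewska-Gwiazda. A note on weak solutions of conservation laws and energy/entropy conservation. \emph{Arch. Ration. Mech. Anal.}, 229:1223--1238, 2018.

\bibitem{Is1} P.~Isett. \emph{H\"older continuous Euler flows in three dimensions with compact support in time}. Princeton University Press, 2017.

\bibitem{Is2} P.~Isett. A proof of Onsager's conjecture. \emph{Ann. of Math. (2)}, 188:871--963, 2018.

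\bibitem{IV} P.~Isett and V.~Vicol. H\"older continuous solutions of active scalar equations. \emph{Ann. PDE}, 1, 2015.

\bibitem{Lax} P.~D. Lax. Asymptotic solutions of oscillatory initial value problems. \emph{Duke Math. J.}, 24:627--646, 1957.

\bibitem{MQ} S.~Mao and P.~Qu. An Onsager-type theorem for the compressible Euler equations. arXiv:2610.41499, 2026.

\bibitem{Ons} L.~Onsager. Statistical hydrodynamics. \emph{Nuovo Cimento (9)}, 6, Suppl.\ 2:279--287, 1949.

\end{thebibliography}

\end{document}
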